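\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{times}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newtheorem{Examples}[Theorem]{Examples}

\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
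\newcommand{\p}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\phi{\varphi}

\begin{document}

\title[Lines and Chern roots]{Lines, Chern roots and the Hartshorne Conjecture for manifolds defined by equations of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\p^N$ be a non-degenerate manifold of dimension $n$ and codimension $c$, defined by equations of degrees $d_1\geq d_2\geq\cdots$. If $n\geq d_1+\cdots+d_c$, we prove that $X$ is a complete intersection, $\mathbb G(1,4)$ or $S^{10}$. For quadrics this is the theorem of Ionescu and Russo. When $n\geq 3c-2$, the inequality $d_1+\cdots+d_c<N$ already forces $X$ to be a complete intersection, and when $n\geq\frac72c-2$ so does $cd_c<N$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper continues the study of complete intersections by means of their lines, begun by Ionescu and Russo in \cite{IR}. We extend their two main theorems from quadrics to equations of arbitrary degrees. In small codimension we obtain the same conclusion from much weaker conditions on the degrees.

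Let $X\subset\p^N$ be an irreducible non-degenerate complex projective manifold of dimension $n$ and codimension $c$. Suppose it is scheme theoretically defined by equations of degrees $d_1\geq\cdots\geq d_m$. According to the {\it Hartshorne Conjecture} \cite{Ha}, $X$ is a complete intersection as soon as $n\geq 2c+1$. Ionescu and Russo proved this for {\it quadratic} manifolds, that is, for $d_1=2$. They also showed that $\mathbb G(1,4)\subset\p^9$ and the spinor variety $S^{10}\subset\p^{15}$ are the only quadratic exceptions with $n=2c$. Watanabe \cite{Wa} then studied quadratic manifolds with $n=2c-1$.

Much less is known for equations of higher degree. Faltings \cite{Fa} and Netsvetaev \cite{Ne} gave criteria involving the number of equations. Bertram, Ein and Lazarsfeld \cite{BEL} and Park \cite{Pa} gave criteria involving the degree of $X$, and Fedorov \cite{Fe} recently settled the case $\deg(X)\leq n-1$. For $d_1\leq D$ with $D\geq3$, the best bound we know of is \cite[Corollary~4.2]{Pa}. It requires $n$ to exceed a polynomial of degree $D$ in $c$; for cubics it reads $n+1\geq c^2(c+1)/2$.

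Our Theorem~\ref{sharp} says that $X$ is a complete intersection if
$$n>d_1+\cdots+d_c,$$
and that $\mathbb G(1,4)$ and $S^{10}$ are the only exceptions when equality holds. For $d_1=2$ these are \cite[Theorems~3.8~(4) and~3.9]{IR}.

Assume now that $n\geq 3c-2$. Theorem~\ref{covered} shows that $X$ is a complete intersection if
$$N>d_1+\cdots+d_c.$$
This is the whole range of degrees in which \cite[Theorem~2.4]{IR} shows that $X$ is covered by lines. In particular, a manifold defined in degree at most $D$, where $D\geq4$, is a complete intersection when $n\geq(D-1)c+1$. Theorem~\ref{hybrid} allows, in addition, a number of equations of unrestricted degrees, so it is not confined to Fano manifolds. For instance, if $n\geq\frac72c-2$, the single inequality $N>cd_c$ suffices, whatever $d_1,\ldots,d_{c-1}$ are. We do not reach the conjectured bound $2c+1$ in all these cases. For cubics our bound is $\max\{2c+1,3c-2\}$; see Remarks~\ref{final} for what is left open.

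The proof in \cite{IR} works with the lines through one general point. We use all the lines of $X$ at once, through the scheme of pairs $(x,y)\in X\times\p^N$ spanning a line of $X$. We write this scheme in two ways as an excess intersection. This gives factorizations of binary forms, from which it follows that the Chern roots of the normal bundle are integers (Theorem~\ref{roots}). We then construct equations of $X$ having these integers as degrees.

Factoring Chern polynomials in the range of Barth's Theorem is the idea behind the criteria of Faltings and Netsvetaev. Counting lines of high contact by Chern classes of twists of the normal bundle is modelled on Ran's use of multisecants in codimension two \cite{Ra}. Fedorov \cite{Fe} also proves that the Chern roots are integers, under his hypothesis and by Mori Theory on a flag bundle. The Riemann--Roch comparison by which we produce equations appears in \cite[Section~4]{Fe}.

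\section{Preliminaries}

\begin{enumerate}
\item[$(*)$] {\it Setting and notation}
\end{enumerate}

We work over $\mathbb C$. By $X\subset\p^N$ we denote an irreducible non-degenerate projective manifold of dimension $n$ and codimension $c$. Hypersurfaces being complete intersections, we assume $c\geq2$. Forms $f_1,\ldots,f_m$ of degrees $d_1\geq\cdots\geq d_m$ define $X$ as a scheme, and $d:=\sum_{i=1}^c(d_i-1)$.

We write $H$ for the hyperplane class, $\N$ for the normal bundle of $X$, $I(X)$ for its homogeneous ideal and $I_D$ for the part of degree $D$ of $I(X)$. The scheme of lines of $X$ through a general point $x$ is $\mathcal L_x\subset\p^{n-1}$. Projectivizations follow Grothendieck's convention. We put $\dim\emptyset=-1$, and a negative upper bound for a dimension means that the set is empty.

A form $f\in I(X)$ of degree $k$ has a differential $df\in H^0(\N^*(k))$. Forms $h_1,\ldots,h_k\in I(X)$ are {\it transversal along $X$} if their differentials are independent at every point of $X$.

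\begin{Lemma}\label{transversal}
Assume $n\geq c$. If $h_1,\ldots,h_k$ are transversal along $X$, then $V(h_1,\ldots,h_k)$ is an integral complete intersection of codimension $k$. For $k=c$ it equals $X$.
\end{Lemma}

\begin{proof}
Each component has dimension at least $N-k\geq n\geq c$, so it meets $X$. Along the connected set $X$ the scheme is smooth of codimension $k$. So it is an irreducible, generically reduced complete intersection, hence integral.
\end{proof}

\begin{enumerate}
\item[$(**)$] {\it Ambient Chern classes}
\end{enumerate}

A class in $H^*(X,\Q)$ is {\it ambient} if it is a polynomial in $H$. Let $E$ be a vector bundle of rank $r\leq n$ with ambient Chern classes. Then $c(E)=\prod_{i=1}^r(1+\lambda_iH)$ for well defined complex numbers $\lambda_i$, which we call the {\it roots} of $E$. We have $c_r(E(-j))=\prod_i(\lambda_i-j)H^r$. So, if $j$ is not a root and $Z\subseteq X$ is a subvariety of dimension at least $r$, every section of $E(-j)|_Z$ has a nonempty zero locus, of dimension at least $\dim Z-r$.

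By the theorems of Barth and Larsen, see \cite[Section~3.2]{La}, $H^{2j}(X,\Q)=\Q H^j$ for $2j\leq n-c$, and $\Pic(X)=\mathbb Z\langle H\rangle$ for $n\geq c+2$. The self-intersection formula gives $c_c(\N)=\deg(X)H^c$. Therefore
\begin{equation}\label{barth}
\text{$\N$ has ambient Chern classes if $n\geq3c-2$.}
\end{equation}

The next lemma is a variant of the criteria in \cite{Fa, Ne}. We need it only for the equality case of Theorem~\ref{sharp}.

\begin{Lemma}\label{few}
Let $X$ be as in $(*)$, with $m\leq n$. If $c_j(\N)$ is ambient for $j\leq m-c$, then $X$ is a complete intersection.
\end{Lemma}

\begin{proof}
We treat the equations one at a time, either keeping or discarding each. At every stage the kept forms will be transversal along $X$, and there will be an exact sequence of vector bundles
$$0\to K\to F\to E\to0$$
in which $K$ has ambient Chern classes. Here $E$ is the quotient of $\N^*$ by the differentials of the kept forms, and $F=\bigoplus\O_X(-d_i)$ corresponds to the untreated forms. This holds at the start, since then $\rk K=m-c$.

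Let $f$ be an untreated form of least degree $k$. Suppose first that the top Chern class of $K(k)$ is nonzero; this includes the case $K=0$. If $df\in H^0(E(k))$ had zeros, they would form a set of dimension at least $n-\rk E\geq\rk K$. On this set $K(k)$ would have a nowhere vanishing section, which is impossible. So we keep $f$, and $K$ does not change.

Suppose now that this Chern class is zero. The bundle $K^*(-k)$ is spanned by the maps $\phi:F\to\O_X(-k)$ given by forms. Hence a general $\phi$ is surjective on $K$, and it is nonzero on the summand of $f$. So $\ker\phi$ maps onto $E$, and it corresponds to forms $f_i-u_if$, where $f_i$ runs over the other untreated forms. We replace the $f_i$ by these forms and discard $f$. The new kernel $K\cap\ker\phi$ has ambient Chern classes.

At the end $E=0$, so $c$ forms have been kept and Lemma~\ref{transversal} applies.
\end{proof}

\begin{enumerate}
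\item[$({*}{*}{*})$] {\it Contact of arcs and lines with $X$}
\end{enumerate}

We use the same letter for a point and for a vector representing it. For a form $f$ of degree $k$ write
$$f(x+ty)=\sum_{j=0}^k t^jf^{(j)}(x,y).$$
Then $f^{(j)}$ is a section of $\O(k-j,j)$ on $X\times\p^N$, and $f^{(k)}=f(y)$.

Suppose that some forms $f$ generate $\I_X$ outside a closed set $B$. A family of lines $\langle x,y\rangle$ over a scheme $T$, none of them contained in $B$, lies in $X$ if and only if the $f^{(j)}$ vanish on $T$ for these forms $f$. Indeed, a fiberwise dense open subset of a $\p^1$-bundle is schematically dense.

An arc $\gamma(t)=x+tz_1+t^2z_2+\cdots$ in $\mathbb C^{N+1}$, with $x\in X$, has {\it contact at least $j$} with $X$ if $t^j$ divides $f(\gamma(t))$ for all $f\in I(X)$. In that case the coefficient of $t^j$ in $f(\gamma(t))$ is a linear function of $df(x)$. So it defines a normal vector $\nu_j(\gamma)$ at $x$, which vanishes exactly when the contact is at least $j+1$. The vector $\nu_j(\gamma)$ is the class of $z_j$ plus a term depending only on $x,z_1,\ldots,z_{j-1}$. For the arcs $x+ty$, homogeneity shows that $\nu_j$ is a section of $\N\otimes\O(-j,j)$ on the locus in $X\times\p^N$ where it is defined.

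\section{Lines and the roots of the normal bundle}

In this section $X$ is as in $(*)$ and $n\geq2c$. Then $\Pic(X)=\mathbb Z\langle H\rangle$, and we define $b$ by
$$\det\N=\O_X(b+c).$$
As $\N(-1)$ is spanned, $b\geq0$. If $X$ is covered by lines, then $\dim\mathcal L_x=n-1-b$.

It will be useful to allow equations which define $X$ only outside a small set.

\begin{Definition}\label{system}
Let $D\geq2$. A {\it system of level $D$} for $X$ consists of forms $g_1,\ldots,g_r\in I(X)$ of degrees $a_i>D$, where $0\leq r\leq c$, and of a closed set $B\subset\p^N$, such that $I_D$ and the $g_i$ generate $\I_X$ outside $B$. Put
$$\sigma:=cD+\sum_{i=1}^r(a_i-D),\qquad e:=\sigma-b-c.$$
The system is {\it admissible} if
$$\sigma\leq N-1\qquad\text{and}\qquad\dim\big((B\cap X)\times B\big)<n+N-\sigma.$$
\end{Definition}

For an admissible system, $b+e\leq n-1$ and $X\not\subseteq B$.

\begin{Examples}\label{ex}
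\begin{enumerate}
\item If $d_1\leq D$ and $cD<N$, then $r=0$ and $B=\emptyset$ give an admissible system.
\item If $d\leq n-1$, take $D=d_c$ and $B=\emptyset$, and let the $g_i$ be the equations of degree greater than $d_c$. This system is admissible, with $\sigma=d+c$ and $b+e=d$.
\end{enumerate}
\end{Examples}

Let $R=\bigoplus_jH^{2j}(X,\Q)$, graded by $j$, and let $R_0=\Q[H]/(H^{n+1})$ be the subring of ambient classes. Let $\alpha$ be the hyperplane class of the second factor of $X\times\p^N$. For $k\leq N$ we identify $H^{2k}(X\times\p^N,\Q)$ with the part of degree $k$ of the polynomial ring $R[\alpha]$.

Call a homogeneous element of degree $k$ of $R[\alpha]$ {\it unitary} if its coefficient of $\alpha^k$ is nonzero. Unitary elements are not zero divisors. Division with remainder shows the following:
\begin{equation}\label{division}
\text{if $P\in R_0[\alpha]$ is unitary and $PP'\in R_0[\alpha]$, then $P'\in R_0[\alpha]$.}
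\end{equation}
For $j\geq1$ consider the unitary elements
$$[\lambda,j]:=(\lambda-j)H+j\alpha,\qquad
A_j:=c_c(\N\otimes\O(-j,j))=\sum_{k=0}^cc_k(\N)(j\alpha-jH)^{c-k}.$$
To a system of level $D$ we attach
$$\Pi:=A_1\cdots A_{D-1}\prod_{i=1}^r\prod_{j=D}^{a_i-1}[a_i,j],\qquad
\Pi':=A_1\cdots A_D\prod_{i=1}^r\prod_{j=D+1}^{a_i}[a_i,j].$$
Their degrees are $\sigma-c$ and $\sigma$.

\begin{Proposition}\label{excess}
Suppose $X$ has an admissible system. Then $X$ is covered by lines, $e\geq0$, and there is a unitary $\Omega\in R[\alpha]$ of degree $b+c$ with the following properties:
\begin{enumerate}
\item $\Omega=A_1U=\alpha^cW$, where $U,W\in R[\alpha]$ are homogeneous of degree $b$.
\item If $c_j(\N)$ is ambient for $j\leq e+1$, there are $Q,Q'\in R_0[\alpha]$, homogeneous of degree $e$, such that
$$\Omega\,Q'=\Pi'\qquad\text{and}\qquad\Omega\,Q=\alpha^c\,\Pi.$$
\end{enumerate}
\end{Proposition}

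\begin{proof}
Let $M\subset X\times\p^N$ be the complement of the diagonal of $X$ and of $(B\cap X)\times B$. What we removed has codimension greater than $\sigma$. Hence restriction to $M$ is injective on cohomology in degrees at most $2\sigma$. For $(x,y)\in M$ the line $\ell=\langle x,y\rangle$ is not contained in $B$.

Let $\U\subset M$ be the scheme of pairs with $\ell\subset X$. Its ideal $\J$ is generated by all the $f^{(j)}$ with $f\in I(X)$. By $({*}{*}{*})$, it is enough to let $f$ run over $I_D$ and the $g_i$.

\smallskip
{\it Step 1: a cycle of the expected dimension on $\U$.}
Let $p:\mathbb L\to M$ be the universal line, $q:\mathbb L\to\p^N$ the evaluation and $S\subset\mathbb L$ the section given by $x$. Over $\U$, the map $q$ takes values in $X$. Since $\N(-1)$ is spanned, $H^1(\N(-1)|_\ell)=0$ for every line $\ell\subset X$. So
$$\E:=p_*\big(q^*\N(-S)\big)$$
is a vector bundle of rank $b+c$ on $\U$, and its formation commutes with base change.

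The pull-back of $\I_X$ maps into $p^*\J(-S)$. Over $\U$ this gives a map $q^*\N^*\to p^*(\J/\J^2)(-S)$, that is, a map $\E^*\to\J/\J^2$. The latter sends the local linear form
$$\nu\longmapsto\text{the coefficient of $t^j$ in $df(\nu)$}$$
to the class of $f^{(j)}$. So it is surjective, and the normal cone $C$ of $\U$ in $M$ embeds in $\E$.

The cone $C$ has pure dimension $n+N$. As in the proof of \cite[Proposition~6.1~(a)]{Fu}, the class $c(\E)\cap s(\U,M)$ is the push-forward of $c(\xi)\cap[\overline C]$. Here $\overline C$ is the projective completion of $C$, and $\xi$ is the universal quotient bundle, of rank $b+c$. Therefore $c(\E)\cap s(\U,M)$ has no component of dimension less than $2n-b$. Let $\omega$ be a cycle representing its component of dimension $2n-b$, and let $\Omega$ be the class of the closure of $\omega$ in $X\times\p^N$.

Suppose $\E$ is a subbundle of a bundle $\F$ of rank $\sigma$ on $\U$. From $c(\F)=c(\F/\E)c(\E)$ we get
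\begin{equation}\label{excessformula}
\{c(\F)\cap s(\U,M)\}_{n+N-\sigma}=c_e(\F/\E)\cap\omega.
\end{equation}

\smallskip
{\it Step 2: first description of $\U$.}
Consider the vector bundle
$$\mathcal V=\bigoplus_{j=1}^D\O(1-j,j)^{\oplus(N+1)}\ \oplus\ \bigoplus_{i=1}^r\bigoplus_{j=D+1}^{a_i}\O(a_i-j,j)$$
on $M$, with fiber coordinates $(z_1,\ldots,z_D;w_{ij})$. Let $\mathcal Z\subset\mathcal V$ be the locus where all $w_{ij}$ vanish and the arc $x+tz_1+\cdots+t^Dz_D$ has contact at least $D+1$ with $X$. It is cut out successively by $\nu_1,\ldots,\nu_D$ and by the $w_{ij}$. Each $\nu_j$ is a section of $\N\otimes\O(-j,j)$ which is affine in $z_j$, with surjective linear part. So $\mathcal Z$ is smooth over $M$, has codimension $\sigma$, and its class is the pull-back of $\Pi'$.

The section $\tau=(y,0,\ldots,0;g_i^{(j)}(x,y))$ of $\mathcal V$ satisfies $\tau^{-1}(\mathcal Z)=\U$ as schemes. The pull-back to $\U$ of the normal bundle of $\mathcal Z$ is
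$$\F'=p_*\big(q^*\N(-S)|_{DS}\big)\ \oplus\ \bigoplus_{i=1}^r\bigoplus_{j=D+1}^{a_i}\O(a_i-j,j).$$
Map $\E$ to $\F'$ by sending a section $\nu$ of $\N|_\ell$, vanishing at $x$, to its $D$-jet at $x$ and to the coefficients of $t^j$ in $dg_i(\nu)$, for $j>D$. If $\nu$ goes to zero and $f$ lies in $I_D$ or is one of the $g_i$, then all coefficients of the polynomial $df(\nu)$ vanish. So $\nu$ vanishes on $\ell\setminus B$, and $\nu=0$. Thus $\E$ is a subbundle of $\F'$. By \cite[Proposition~6.1~(a) and Section~19.2]{Fu} and \eqref{excessformula},
\begin{equation}\label{first}
\Pi'|_M\ \text{ is the class of }\ c_e(\F'/\E)\cap\omega.
\end{equation}

\smallskip
{\it Step 3: second description of $\U$.}
Repeat Step 2 with coordinates $z_1,\ldots,z_{D-1}$ and $w_{ij}$, where now $D\leq j\leq a_i-1$. Define $\mathcal Z$ by three conditions: the $w_{ij}$ vanish, the contact is at least $D$, and $y\in X$. Again $\mathcal Z$ is smooth of codimension $\sigma$, and its class is $\deg(X)\alpha^c\Pi$. The last coefficient of $f(x+ty)$ is $f(y)$, so we still have $\tau^{-1}(\mathcal Z)=\U$. The normal bundle pulls back to
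$$\F=p_*\big(q^*\N(-S)|_{(D-1)S}\big)\ \oplus\ \mathrm{pr}_2^*\N\ \oplus\ \bigoplus_{i=1}^r\bigoplus_{j=D}^{a_i-1}\O(a_i-j,j).$$
Map $\E$ to $\F$ as before, using $\nu(y)$ for the middle summand. The same argument shows that $\E$ is a subbundle. Hence
\begin{equation}\label{second}
\deg(X)\,\alpha^c\Pi|_M\ \text{ is the class of }\ c_e(\F/\E)\cap\omega.
\end{equation}

\smallskip
{\it Step 4: conclusion.}
By Step 2, the unitary class $\Pi'$ is supported on the closure of $\U$. So $\U$ dominates $X$. Thus $X$ is covered by lines, and $e=\rk(\F'/\E)\geq0$. All lines through a general $x\in X$ are free. So over an open subset of $X$ the scheme $\U$ is smooth of dimension $2n-b$, and there $\omega=[\U]$. The coefficient of $\alpha^{b+c}$ in $\Omega$ is then the degree of the cone swept out by the lines through $x$. Hence $\Omega$ is unitary.

The closure of $\U$ lies in the projective subbundle $\{(x,y)\mid y\in T_xX\}$ of $X\times\p^N$. This subbundle has class $A_1$, and all its cohomology is restricted from $X\times\p^N$. So $A_1$ divides $\Omega$. The closure of $\U$ also lies in $X\times X$, so $\alpha^c$ divides $\Omega$ by the K\"unneth formula. This proves (1).

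For (2), note that $\mathbb L=\p(\O(1,0)\oplus\O(0,1))$, and that on $\U$ the Grothendieck--Riemann--Roch Theorem gives
\begin{equation}\label{GRR}
\ch(\E)=p_*\big(q^*\ch(\N)\cdot\exp(-S)\cdot\td(T_p)\big).
\end{equation}
If $c_j(\N)$ is ambient for $j\leq e+1$, it follows that the Chern classes of $\E$ of degree at most $e$ are polynomials in $H$ and $\alpha$. The same holds for $\F$ and $\F'$. So $c_e(\F'/\E)$ and $c_e(\F/\E)/\deg(X)$ are restrictions of such polynomials $Q'$ and $Q$. Now (2) follows from \eqref{first} and \eqref{second}.
\end{proof}

The identities in (2) have degree $\sigma$, which may exceed $n$, and they hold only modulo $H^{n+1}$. In the next proof we cancel common factors until they become identities between binary forms.

\begin{Theorem}\label{roots}
Let $X$ be as in $(*)$, with $n\geq2c$. Suppose that $X$ has an admissible system $(g_1,\ldots,g_r;B)$ of level $D$.
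\begin{enumerate}
\item If $2b\leq n-c$ or $2e+2\leq n-c$, then $\N$ has ambient Chern classes.
\item If $\N$ has ambient Chern classes, then at least $c-r$ of its roots, counted with multiplicity, belong to $\{1,\ldots,D\}$.
\item If $\N$ has ambient Chern classes and $g_1,\ldots,g_r$ are transversal along $X$, then $X$ is a complete intersection.
\end{enumerate}
\end{Theorem}

\begin{proof}
We use the notation of Proposition~\ref{excess}. The elements $U,W,Q,Q'$ are unitary, being factors of unitary elements. When part (2) of that proposition applies, we have $Q\Pi'=\alpha^cQ'\Pi$. Cancelling the common factors of $\Pi$ and $\Pi'$, and then $\alpha^r$, we obtain
\begin{equation}\label{short}
a_1\cdots a_r\,Q\,A_D=\alpha^{c-r}\,Q'\prod_{i=1}^r[a_i,D].
\end{equation}
This identity has degree $e+c$.

(1) It is enough to show that some $A_j$ lies in $R_0[\alpha]$. If $2b\leq n-c$, then $U,W\in R_0[\alpha]$ by Barth's Theorem, and \eqref{division} applies to $A_1U=\alpha^cW$. If $2e+2\leq n-c$, Barth's Theorem shows that \eqref{short} holds, and \eqref{division} applies to it.

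(2) Let $\lambda_1,\ldots,\lambda_c$ be the roots of $\N$. By \eqref{division}, $\Omega$, $U$ and $W$ lie in $R_0[\alpha]=\Q[H,\alpha]/(H^{n+1})$. In degrees at most $n$ this ring coincides with the polynomial ring $\Q[H,\alpha]$. So we may view $U,W,Q,Q'$ and $A_j=\prod_i[\lambda_i,j]$ as binary forms. We view $\Pi$ and $\Pi'$ as the corresponding products of binary forms. The identities
$$UQ'=\Pi'/A_1,\qquad WQ=\Pi$$
have degree $b+e\leq n-1$, so they hold in $\Q[H,\alpha]$. We claim that
\begin{equation}\label{claim}
\Pi'=\alpha^cWQ'\quad\text{in }\Q[H,\alpha].
\end{equation}
Since $(b+c)+(e+c)\leq n-1+2c<2n$, one of the numbers $b+c$ and $e+c$ is at most $n$. If $b+c\leq n$, then $A_1U=\alpha^cW$ holds in $\Q[H,\alpha]$, and multiplying by $Q'$ gives \eqref{claim}. If $e+c\leq n$, then \eqref{short} holds in $\Q[H,\alpha]$. Restoring the cancelled factors, we get $Q\Pi'=\alpha^cQ'\Pi=\alpha^cQ'WQ$ in this ring, which again gives \eqref{claim}.

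So $\alpha$ divides at least $c$ of the linear factors of $\Pi'$. Now $\alpha$ divides $[\lambda,j]$ only if $\lambda=j$. Exactly $r$ of the factors $[a_i,j]$ have this property. Hence $\lambda_i=j$ for at least $c-r$ pairs $(i,j)$ with $1\leq j\leq D$.

(3) The bundle $\bigoplus\O_X(a_i)$ is a quotient of $\N$, so $a_1,\ldots,a_r$ are roots of $\N$. By (2), the remaining roots lie in $\{1,\ldots,D\}$. Thus the roots are positive integers $\lambda_1\leq\cdots\leq\lambda_c$, with sum $b+c\leq N-1$ and product $\deg(X)$.

Let $X^\circ\subset\p^N$ be a smooth complete intersection of type $(\lambda_1,\ldots,\lambda_c)$. By Riemann--Roch, $X$ and $X^\circ$ have the same Hilbert polynomial. Both are Fano, so Kodaira vanishing gives
\begin{equation}\label{hilbert}
h^0(\O_X(l))=h^0(\O_{X^\circ}(l))\qquad\text{for all }l\geq0.
\end{equation}

We first construct forms $h_i$ of degree $\lambda_i$, one for each root $\lambda_i<D$, which are transversal along $X$. Assume that $h_1,\ldots,h_k$ have been found and that $l:=\lambda_{k+1}<D$. By Lemma~\ref{transversal}, $Y=V(h_1,\ldots,h_k)$ is an integral complete intersection, and $h^0(\O_Y(l))>h^0(\O_{X^\circ}(l))$. By \eqref{hilbert} there are a form $h\in I_l$ and a point $y\in Y$ with $h(y)\neq0$.

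The bundle $\N'=N_{X/Y}$ has rank $c'=c-k$, and all its roots are at least $l$. Suppose that $dh\in H^0(\N'^*(l))$ has a nonempty zero locus $Z$. Then $\dim Z\geq n-c'$. The line $\langle x,y\rangle$ lies in $Y$ when $h_i^{(j)}(x,y)=0$ for $i\leq k$ and $1\leq j\leq\lambda_i-1$. These are at most $k(l-1)$ equations in $x$, each of positive degree. Since $cl\leq c(D-1)<n$, they define a closed set $Z_1\subseteq Z$ with
$$\dim Z_1\geq n-c'-k(l-1)\geq c'(l-1).$$
Let $Z_j\subseteq Z_1$ be the set of points $x$ for which $x+ty$ has contact at least $j$ with $X$. These lines lie in $Y$, so on $Z_j$ the section $\nu_j$ takes values in $\N'(-j)$. Its zero locus is $Z_{j+1}$. No $j<l$ is a root of $\N'$, so $(**)$ gives by induction $\dim Z_j\geq c'(l-j)$ for $j\leq l$. In particular there is a point $x\in Z_l$.

Since $x\in Z$, near $x$ we have $h\in(h_1,\ldots,h_k)+\mathfrak m_x\I_X$. Therefore $h(x+ty)$ is divisible by $t^{l+1}$. As $h$ has degree $l$, it vanishes on the whole line, contradicting $h(y)\neq0$. So $Z=\emptyset$, and we take $h_{k+1}=h$.

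Now let $x\in X\setminus B$. For every $l$, the differentials at $x$ of the forms in $I_l$ span a space of dimension at least $\#\{i\mid\lambda_i\leq l\}$. For $l<D$ this follows from the construction of the $h_i$. For $l\geq D$ the number in question is $c-\#\{i\mid a_i>l\}$, and the assertion follows from Definition~\ref{system}. So we can choose $F_i\in I_{\lambda_i}$, for $i=1,\ldots,c$, with independent differentials at $x$. Then $dF_1\wedge\cdots\wedge dF_c$ is a nonzero section of $(\det\N^*)(\sum\lambda_i)=\O_X$. It vanishes nowhere, and we conclude by Lemma~\ref{transversal}.
\end{proof}

\section{Around the Hartshorne Conjecture; equations of arbitrary degrees}

To apply Theorem~\ref{roots}~(3) we need the equations of high degree to be transversal along $X$. The first lemma achieves this, at the cost of a small set $B$. The second lemma then replaces these equations by linear ones.

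\begin{Lemma}\label{select}
Let $X$ be as in $(*)$, with $n\geq2c$, and assume that $\N$ has ambient Chern classes. Let $D\geq2$, and suppose that the number $s$ of equations of degree greater than $D$ satisfies $s\leq n+2-2c$. Then $X$ has a system $(g_1,\ldots,g_r;B)$ of level $D$ such that:
\begin{enumerate}
\item the $g_i$ are transversal along $X$, and their degrees form a subsequence of $d_1,\ldots,d_s$;
\item $\dim(B\cap X)\leq c+s-2r-2$ and $\dim B\leq c+s-2r-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We treat $f_1,\ldots,f_s$ in this order. Each will be either discarded, or modified and kept. Throughout, the following will hold:
\begin{itemize}
\item the kept, discarded and untreated forms, together with $I_D$, generate $\I_X$;
\item the kept forms are transversal along $X$;
\item no discarded form has degree equal to a root of $\N'$, where $\N'\subseteq\N$ is the subbundle annihilated by the differentials of the kept forms.
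\end{itemize}

At a given stage put $c'=\rk\N'$, and let $u$ be the number of discarded forms. Let $\J$ be the ideal sheaf generated by $I_D$ and by the kept and untreated forms, and put $\mathcal C=\I_X/(\J+\I_X^2)$. We claim that
\begin{equation}\label{resultant}
\dim\p(\mathcal C)\leq c'+u-2.
\end{equation}
The sheaf $\mathcal C$ is a quotient of $\N'^*$. It is also a quotient of $\bigoplus\O_X(-d_j)$, the sum being over the discarded forms. In particular, we may assume $c',u>0$. On $\p(\mathcal C)$ the class $\zeta=c_1(\O(1))$ satisfies
$$\prod_{\lambda\text{ root of }\N'}(\zeta+\lambda H)=0,\qquad\prod_{f_j\text{ discarded}}(\zeta+d_jH)=0.$$
Two coprime binary forms of degrees $c'$ and $u$ generate all forms of degree $c'+u-1$. Since $\zeta+kH$ is ample for large $k$, \eqref{resultant} follows.

Let $f_i$ be the first untreated form. If $d_i$ is not a root of $\N'$, we discard $f_i$. Otherwise, replace $f_i$ by a general combination $g$, of degree $d_i$, of $f_i,\ldots,f_s$ and of elements of $I_D$. Such combinations span $\N'^*(d_i)$ outside $\Supp\mathcal C$, and
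$$\dim\Supp\mathcal C\leq c+s-3<n-c'.$$
Every component of the zero locus of $dg\in H^0(\N'^*(d_i))$ has dimension at least $n-c'$. So none lies in $\Supp\mathcal C$, and this locus is empty or of pure codimension $c'$. Since $c_{c'}(\N'^*(d_i))=0$, it is empty. We keep $g$. The roots of the new $\N'$ are among those of the old one, so the three conditions are preserved.

At the end, let $g_1,\ldots,g_r$ be the kept forms and put $B=\Supp(\I_X/\J)$. Now $c'+u=c+s-2r$. By Nakayama's Lemma $B\cap X=\Supp\mathcal C$, which gives the first bound in (2).

Let $B'$ be a component of $B$ not contained in $X$. Then $\J$ vanishes on $B'$. If $B'\cap X=\emptyset$, the discarded forms have no common zero on $B'$, so $\dim B'\leq u-1$. Otherwise, the exceptional divisor of the blow-up of $B'$ along $\I_X\O_{B'}$ embeds in $\p(\mathcal C)$. Then $\dim B'\leq c'+u-1$ by \eqref{resultant}.
\end{proof}

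\begin{Lemma}\label{remove}
Let $X$ be as in $(*)$, with $n\geq2c$. Let $(g_1,\ldots,g_r;B)$ be a system of level $D$, with $0<r<c$ and with the $g_i$ transversal along $X$. Put $c'=c-r$, and assume that $\dim(B\cap X)\leq n-c'-2$ and $\dim B<n$. Then there is an irreducible non-degenerate $n$-dimensional manifold $X'\subset\p^{n+c'}$ such that:
\begin{enumerate}
\item $X'$ is scheme theoretically defined by forms of degree $D$ outside a closed set $B'$, with $\dim B'\leq\dim B$ and $\dim(B'\cap X')\leq\dim(B\cap X)$;
\item if $X'$ is a complete intersection, so is $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\I_0$ and $\mathcal G$ be the ideal sheaves generated by $I_D$ and by the $g_i$, respectively. Let $\N'^*$ be the quotient of $\N^*$ by the $dg_i$, and put $X^*=X\setminus B$. At a point $x\in X^*$, choose $\phi_1,\ldots,\phi_{c'}\in I_D$ which generate $\I_X$ together with the $g_i$. We claim that, for all such $x$ and $\phi$ and for all $j\geq1$,
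\begin{equation}\label{order}
\I_0\subseteq(\phi_1,\ldots,\phi_{c'})+\mathcal G^j\quad\text{at }x.
\end{equation}

This is clear for $j=1$. Assume it for $j$, and put $\mathcal K=(\I_0+\mathcal G^j)\otimes\O_{X^*}$. This sheaf is locally free, with a local basis formed by the $\phi_i$ and by the monomials of degree $j$ in the $g_i$. So we have an exact sequence
$$0\to S^j\Big(\bigoplus\O_{X^*}(-a_i)\Big)\to\mathcal K\to\N'^*|_{X^*}\to0.$$
Its first term is a sum of line bundles $\O(-k)$ with $k>D$.

A general linear section $T$ of $X$ of dimension $c'+1$ lies in $X^*$. On $T$ the bundle $\N'^*(D)$ is spanned. So Le Potier's Theorem \cite[Theorem~7.3.5]{La} gives $H^1(T,\N'(-k))=0$ for $k>D$, and the sequence splits on $T$. There is no nonzero map $\O_T(-D)\to\O_T(-k)$. Hence the map $I_D\otimes\O(-D)\to\mathcal K$ has rank $c'$ along $T$, and therefore at a general point of $X$. Write $f\in I_D$ near $x$ as a combination of the $\phi_i$ and of the monomials of degree $j$ in the $g_i$. The coefficients of the monomials must then vanish on $X$. This proves \eqref{order} for $j+1$.

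By Krull's Theorem, $\I_0=(\phi_1,\ldots,\phi_{c'})$ at $x$. So $V(I_D)$ is smooth of dimension $n+r$ along $X^*$. Let $Y$ be its irreducible component containing $X$, with the reduced structure. The set $Y\cap V(\mathcal G)$ lies in $X\cup B$, and its components have dimension at least $n>\dim B$. So it equals $X$, and the intersection is transversal along $X^*$.

Let $x$ be any point of $X$, and let $z_1,\ldots,z_n$ be functions inducing local parameters on $X$ at $x$. The divisors of $g_1,\ldots,g_r,z_1,\ldots,z_n$ meet $Y$ at $x$ with multiplicity one. By \cite[Proposition~7.2]{Fu}, $Y$ is smooth at $x$ and these functions are local parameters on $Y$. Thus $X=Y\cap V(\mathcal G)$ as schemes. Moreover $\Sing(Y)$ misses $V(\mathcal G)$, so it has dimension less than $r$.

The set $B_0=\Supp(\I_Y/\I_0)$ lies in $V(I_D)$ and misses $X^*$. Hence $B_0\cap V(\mathcal G)\subseteq B$, and so
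$$\dim B_0\leq\dim B+r,\qquad\dim(B_0\cap Y)\leq\dim(B\cap X)+r.$$
Let $X'$ and $B'$ be the sections of $Y$ and $B_0$ by a general linear space of codimension $r$. Then (1) holds.

For (2), recall that an integral variety $Y$ is a complete intersection if a general hyperplane section is a complete intersection of positive dimension. Indeed, the maps $H^1(\I_Y(k-1))\to H^1(\I_Y(k))$ are then all surjective, so these groups vanish and the equations of the section lift. The lifts define a complete intersection containing $Y$, of the same dimension and degree. Applying this $r$ times, we see that $Y$ is a complete intersection if $X'$ is. Then so is $X=Y\cap V(\mathcal G)$.
\end{proof}

We come to the main results. Note that $d\leq n-1$ means $d_1+\cdots+d_c<N$.

\begin{Theorem}\label{covered}
Let $X\subset\p^N$ be as in $(*)$, with $d\leq n-1$. Let $s$ be the number of equations of degree greater than $d_c$.
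\begin{enumerate}
\item If $n\geq\max\{2c,\,2c+s-2\}$, then $X$ is a complete intersection if and only if $\N$ has ambient Chern classes.
\item If $n\geq3c-2$, then $X$ is a complete intersection.
\end{enumerate}
\end{Theorem}

\begin{proof}
In (1) the condition is clearly necessary. Conversely, take the system of level $D=d_c$ given by Lemma~\ref{select}. Since $s-r$ equations of degree greater than $D$ were discarded, $\sigma\leq d+c-(s-r)\leq N-1-(s-r)$. Moreover,
$$\dim\big((B\cap X)\times B\big)\leq2c+2s-4r-3\leq n-1+s-4r<n+N-\sigma.$$
So the system is admissible, and Theorem~\ref{roots}~(3) applies.

As $c\geq2$ and $s\leq c-1$, part (2) follows from (1) and \eqref{barth}.
\end{proof}

\begin{Theorem}\label{hybrid}
Let $X\subset\p^N$ be as in $(*)$, with $n\geq3c-2$, and let $D\geq2$ be an integer with $cD<N$. Assume that the number $s$ of equations of degree greater than $D$ satisfies
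$$s\leq\min\Big\{n+2-2c,\ n+1-\frac{(D+1)c}2\Big\}.$$
Then $X$ is a complete intersection.
\end{Theorem}

\begin{proof}
By \eqref{barth}, we may take the system given by Lemma~\ref{select}. Put $c'=c-r$. If $r=c$, we are done by Lemma~\ref{transversal}. If $r=0$, put $X'=X$ and $B'=B$. If $0<r<c$, then $2c+s-3r\leq n$. Hence $\dim(B\cap X)\leq n-c'-2$ and $\dim B<n$, and we take $X'$ and $B'$ from Lemma~\ref{remove}.

It remains to show that $X'\subset\p^{n+c'}$ is a complete intersection, and we may assume $c'\geq2$. The set $B'$, with no forms $g_i$, is a system of level $D$ for $X'$. It has $\sigma=c'D\leq n+c'-1$, because $c(D-1)\leq n-1$. Furthermore,
$$\dim\big((B'\cap X')\times B'\big)\leq2c+2s-3<2n-c(D-1)\leq n+(n+c')-\sigma.$$
So this system is admissible. Since $n\geq3c'-2$, we conclude by \eqref{barth} and Theorem~\ref{roots}~(3).
\end{proof}

\begin{Corollary}\label{degrees}
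Let $X\subset\p^N$ be as in $(*)$. Then $X$ is a complete intersection in each of the following cases:
\begin{enumerate}
\item $d_1\leq3$ and $n\geq\max\{2c+1,\,3c-2\}$;
\item $d_1\leq D$ for some $D\geq4$, and $n\geq(D-1)c+1$;
\item $cd_c<N$ and $n\geq\frac72c-2$;
\item $cd_c<N$, $d_c\neq4$ and $n\geq3c-2$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Cases (1) and (2) follow from Theorem~\ref{covered}~(2). For (3) and (4), apply Theorem~\ref{hybrid} with $D=d_c$. As $s\leq c-1$, it is enough to check that $(D+3)c\leq2n+4$. For $D\leq4$ this follows from the assumed bound on $n$. For $D\geq5$ we have $(D+3)c\leq2(D-1)c<2n$.
\end{proof}

The last theorem does not assume $n\geq3c-2$.

\begin{Theorem}\label{sharp}
Let $X\subset\p^N$ be as in $(*)$.
\begin{enumerate}
\item If $n>d_1+\cdots+d_c$, then $X$ is a complete intersection.
\item If $n=d_1+\cdots+d_c$, then $X$ is a complete intersection or is projectively equivalent to one of the following:
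\begin{enumerate}
\item[(a)] $\mathbb G(1,4)\subset\p^9$;
\item[(b)] $S^{10}\subset\p^{15}$.
\end{enumerate}
\end{enumerate}
\end{Theorem}

\begin{proof}
Assume that $n\geq d+c$ and that $X$ is not a complete intersection. Let $s$ be the number of equations of degree greater than $d_c$. Then $s\leq d-c$, so $n\geq2c+s$. By Theorem~\ref{covered}~(1), some Chern class of $\N$ is not ambient. Theorem~\ref{roots}~(1), applied to the system of Examples~\ref{ex}~(2), gives
$$2b\geq n-c+1,\qquad 2e\geq n-c-1.$$
Adding these inequalities, we get $d=b+e\geq n-c$. Hence $n=d+c$, which proves (1).

Both inequalities are now equalities, so $d=2b-1$ and $e=b-1$. By \eqref{barth} we have $n\leq3c-3$, that is, $d\leq2c-3$. It follows that $d_c=2$ and $b\leq c-1$. If $s=0$, then $X$ is quadratic with $n=2c$, and (2) is \cite[Theorem~3.9]{IR}. So we assume $s\geq1$ and look for a contradiction. At every point of $X$, the differentials of the quadrics through $X$ span a space of dimension at least $c-s$.

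Suppose first that this dimension is $c-s$ at a general point. Then it is $c-s$ everywhere, so $f_1,\ldots,f_s$ are transversal along $X$. Lemma~\ref{remove}, with $D=2$ and $B=\emptyset$, gives a quadratic manifold $X'$ of dimension $n$ and codimension $c-s$. By part (1), $X'$ is a complete intersection. Hence so is $X$, a contradiction.

Suppose next that this dimension is larger at a general point $x$. Then $X$ is defined near $x$ by $c$ forms $h_1,\ldots,h_c$, of which at most $s-1$ are taken from $f_1,\ldots,f_s$, the others being quadrics. By $({*}{*}{*})$, $\mathcal L_x\subset\p^{n-1}$ is scheme theoretically defined by the forms $h_i^{(j)}(x,\cdot)$ with $j\geq2$. Their number $\mu$ is at most $d-1$. We have
$$\dim\mathcal L_x=n-1-b=b+c-2\geq2b-1=d.$$
In particular $\dim\mathcal L_x\geq\frac{n-1}2$. So $\mathcal L_x$ is smooth, irreducible and non-degenerate, by a theorem of Hwang \cite{Hw}; see \cite[Theorem~2.2~(3)]{IR}.

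All lines through $x$ are free. So the normal bundle of $\mathcal L_x$ in the space $\p^{N-1}$ of lines through $x$ is the restriction of the bundle $\E$ from the proof of Proposition~\ref{excess}. Since $2e\leq n-c$, the classes $c_j(\N)$ are ambient for $j\leq e$. By \eqref{GRR}, the Chern classes of $N_{\mathcal L_x/\p^{n-1}}$ are ambient in degrees at most $e-1$. Now $\mathcal L_x$ has codimension $b$, and $\mu-b\leq e-1$. So $\mathcal L_x$ is a complete intersection by Lemma~\ref{few}.

By \cite[Theorem~2.4~(4)]{IR}, if $\Pic(X)=\mathbb Z\langle H\rangle$ and $\mathcal L_x$ is a complete intersection of dimension at least $\frac{n-1}2$, then $\dim\mathcal L_x\leq n-c-1$. This means $b\geq c$, contradicting $b\leq c-1$.
\end{proof}

\begin{Remarks}\label{final}
\begin{enumerate}
\item The manifolds (a) and (b) show that the inequality in Theorem~\ref{sharp}~(1) cannot be weakened. Corollary~\ref{degrees}~(1) is optimal for $c=3$. Indeed, the $6\times6$ Pfaffians of a general skew-symmetric $7\times7$ matrix of linear forms on $\p^9$ are cubics, and they define a sixfold which is not a complete intersection.

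\item For manifolds with $d\leq n-1$, our results leave the Hartshorne Conjecture open only in the range
$$2c+1\leq n\leq\min\{3c-3,\ d+c-1\}.$$
This range is empty if $c\leq3$, if $d\leq c+1$, or if $d\geq3c-3$.

\item Suppose $X$ is defined by cubics and $n\geq2c+1$. Then Examples~\ref{ex}~(1) applies with $D=3$. By Theorem~\ref{roots}~(3), $X$ is a complete intersection if and only if the classes $c_j(\N)$ with $\frac{n-c}2<j<c$ are multiples of $H^j$. So for cubics the conjecture is equivalent to this statement on Chern classes, which we have not been able to prove.
\end{enumerate}
\end{Remarks}

\end{document}
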